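# Brunn–Minkowski inequalities for nonlocal torsion, and the failure of log-concavity for fractional ground states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Brunn–Minkowski inequality for fractional torsional rigidity. It holds for every order $\alpha\in(0,2)$, every nondegenerate symmetric stable operator and arbitrary bounded open sets. For convex sets we also prove power concavity and the Brunn–Minkowski inequality for the fractional $p$-Laplacian when $p(1-s)\le2$. Finally, we show that the Brascamp–Lieb theorem on ground states has no fractional analogue. The ground state of $(-\Delta)^{\alpha/2}$ on a convex domain need not be log-concave if $n\ge2$, and can have nonconvex superlevel sets if $n\ge3$.

## 1. Introduction

Three classical theorems concern the Dirichlet Laplacian on convex domains:

- the square root of the torsion function is concave (Makar-Limanov [ML], Borell [Bo3], Kennington [Ke]);
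- torsional rigidity satisfies a Brunn–Minkowski inequality (Borell [Bo3]);
- the ground state is log-concave (Brascamp–Lieb [BL]).

Sakaguchi [Sa] and Colesanti–Cuoghi–Salani [CCS] extended the first two to the $p$-Laplacian.

### Previous nonlocal results

Bañuelos asked for a fractional version of the first theorem. Kulczycki [Ku] proved it for $\alpha=1$, $n=2$, and Li–Shi [LS] treated $\alpha=1$ in higher dimensions. The strongest result is that of Liu–Shi–Zhang [LSZ]. For $(-\Delta)^{\alpha/2}$ on a bounded convex domain, they prove that the torsion function satisfies $D^2(u^{1/\alpha})<0$. They also prove the analogue of Kennington's theorem for concave sources, and show that their exponents are optimal. These results concern one convex domain and the linear isotropic operator.

For Riesz capacity, Clark–Laugesen [CL] proved a Brunn–Minkowski inequality for orders $\alpha\le1$. To my knowledge, none was known for nonlocal torsional rigidity.

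The question whether the third theorem extends to stable processes goes back at least to Bañuelos–Kulczycki–Méndez-Hernández [BKM]. De Nitti–Fernández-Real–Grube–Prasad [DFGP] proved that the fractional ground state is superharmonic, so the answer is yes on an interval. To my knowledge, the question was open for general convex domains in every dimension $n\ge2$.

### Results

Let $n\ge2$ and $0<\alpha<2$. Let $\mu$ be a finite even measure on $S^{n-1}$ that is not supported in a hyperplane. Put
$$L_\varepsilon u(x)=\int_{S^{n-1}}\int_\varepsilon^\infty\big(u(x+r\theta)-u(x)\big)\frac{dr}{r^{1+\alpha}}\,d\mu(\theta),\qquad Lu=\lim_{\varepsilon\to0}L_\varepsilon u.$$
These are the generators of all nondegenerate symmetric $\alpha$-stable processes. Examples are $-(-\Delta)^{\alpha/2}$ and $-\sum_i(-\partial_i^2)^{\alpha/2}$.

For a bounded open set $\Omega$, let $u_\Omega$ be the weak solution of $-Lu=1$ in $\Omega$, taken in the closure of $C_c^\infty(\Omega)$ in $H^{\alpha/2}(\mathbb R^n)$. It is the expected exit time from $\Omega$. The torsional rigidity is $T(\Omega)=\int u_\Omega$.

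**Theorem A.** *For all nonempty bounded open sets $\Omega_0,\Omega_1\subset\mathbb R^n$,*
$$u_{\Omega_0+\Omega_1}(y+z)^{1/\alpha}\ge u_{\Omega_0}(y)^{1/\alpha}+u_{\Omega_1}(z)^{1/\alpha}\qquad(y\in\Omega_0,\ z\in\Omega_1),\tag{1}$$
$$T(\Omega_0+\Omega_1)^{\frac1{n+\alpha}}\ge T(\Omega_0)^{\frac1{n+\alpha}}+T(\Omega_1)^{\frac1{n+\alpha}}.\tag{2}$$
*Equality holds in (2) for homothetic convex sets. Conversely, equality forces $\Omega_0,\Omega_1$ to be homothetic convex sets up to null sets.*

Since $u_{t\Omega}(tx)=t^\alpha u_\Omega(x)$, inequality (1) has two immediate consequences.

- If $\Omega$ is convex, then $u_\Omega^{1/\alpha}$ is concave. This answers Bañuelos's question for every such stable process.
- Taking $\Omega_0=\Omega$ and $\Omega_1=-\Omega$ gives $\sup u_\Omega\le u_{(\Omega-\Omega)/2}(0)$. So the ball has the largest expected exit time among sets of given diameter, even without rotation invariance.

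Next let $0<s<1$, $p>1$, $J(t)=|t|^{p-2}t$, and
$$\mathcal E(u,\varphi)=\frac12\iint\frac{J(u(x)-u(y))\,(\varphi(x)-\varphi(y))}{|x-y|^{n+sp}}\,dx\,dy.$$
The solution of $(-\Delta_p)^su=f$ in $\Omega$ is the unique $u\in W_0^{s,p}(\Omega)$ with $\mathcal E(u,\varphi)=\int f\varphi$ for all $\varphi\in W_0^{s,p}(\Omega)$. Here $W_0^{s,p}(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in $W^{s,p}(\mathbb R^n)$.

**Theorem B.** *Assume $p(1-s)\le2$. Let $0\le\gamma\le1$ and $q=(sp+\gamma)/(p-1)$. Let $\Omega_0,\Omega_1$ be bounded convex domains and $\Omega=\Omega_0+\Omega_1$. Let $a_0,a_1,a$ be positive concave functions on these three domains, with $a(y+z)\ge a_0(y)+a_1(z)$. Let $u_0,u_1,u$ be the solutions with right-hand sides $a_0^\gamma,a_1^\gamma,a^\gamma$. Then*
$$u(y+z)^{1/q}\ge u_0(y)^{1/q}+u_1(z)^{1/q}\qquad(y\in\Omega_0,\ z\in\Omega_1).\tag{3}$$
*In particular, $u_0^{1/q}$ is concave in $\Omega_0$. For $\gamma=0$, the functional $\Omega\mapsto(\int u)^{1/(n+q)}$ is superadditive on convex domains, with equality exactly for homothetic pairs.*

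The hypothesis holds for all $s$ if $p\le2$, and for $s\ge1-2/p$ if $p>2$.

**Theorem C.** *Let $0<\alpha<2$, and let $\phi_\Omega$ be the positive first eigenfunction of $(-\Delta)^{\alpha/2}$ on $\Omega$ with zero exterior values.*

1. *Let $n\ge2$ and $\Omega_R=\{(x,z)\in\mathbb R^{n-1}\times\mathbb R:|x|+|z|/R<1\}$. For all large $R$, the function $\phi_{\Omega_R}$ is not log-concave.*
2. *For $n\ge3$ there is a bounded convex domain whose ground state has a nonconvex superlevel set.*

For the linear isotropic operator on a single convex domain, the concavity assertions of Theorems A and B are due to [LSZ]. What is new is the Brunn–Minkowski inequalities, the treatment of nonconvex sets, general stable operators and $p\ne2$, and Theorem C.

### Method

Theorems A and B use the central idea of Ishige–Liu–Salani [ILS]. The Minkowski convolution of two solutions, formed with the power that matches the equation, is a subsolution. Comparison then gives an inequality between three solutions. In [ILS] this idea proves the Borell–Brascamp–Lieb inequality.

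The subsolution step in [ILS] is an inequality between Hessians, which is not enough for a nonlocal operator. We replace it by slicing the region under the graph along rays. In Theorem A, the inequality needed on each ray is the one-dimensional Borell–Brascamp–Lieb inequality at its critical exponent.

Theorem C shows that no such pointwise argument can work for ground states.

## 2. Cited tools

Write $M_t(a,b)=((a^t+b^t)/2)^{1/t}$ and $M_{-\infty}=\min$.

**Borell–Brascamp–Lieb inequality** ([Bo2], [BL]; see [ILS, Theorems 1.1 and 1.2]). Let $t\ge-1/d$, $t\neq0$. Let $f,g,h\ge0$ on $\mathbb R^d$ have finite positive integrals, and suppose $h(\frac{y+z}2)\ge M_t(f(y),g(z))$ whenever $f(y)g(z)>0$. Then
$$\int h\ge M_{t/(1+dt)}\Big(\int f,\int g\Big),$$
where the index is $-\infty$ if $t=-1/d$. If $t>0$ and equality holds, then $\{f>0\}$ and $\{g>0\}$ are homothetic convex sets up to null sets (Dubuc [Du]).

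Take $t=1/q$ and $h(x)=2^{-q}u(2x)$. We see that a pointwise inequality of the form (3) implies
$$\Big(\int u\Big)^{\frac1{n+q}}\ge\Big(\int u_0\Big)^{\frac1{n+q}}+\Big(\int u_1\Big)^{\frac1{n+q}},$$
with the stated necessary condition for equality. Homothetic convex sets give equality by scaling. For the concavity in Theorem B, take $\Omega_1=\Omega_0$, $a_1=a_0$ and $a(x)=2a_0(x/2)$, so that $u(x)=2^qu_0(x/2)$. **For Theorems A and B it therefore suffices to prove (1) and (3).**

**Regularity.** The weak solutions above are nonnegative, bounded, and continuous inside the domain. They increase with the domain, and they converge a.e. along exhaustions. On a smooth bounded open set $D$ we also use the following.

- $u_D\in C^{\alpha/2}(\mathbb R^n)\cap C^{\alpha+\delta}_{\rm loc}(D)$ for some $\delta>0$ [RS, Theorems 1.1 and 1.2]. Hence $Lu_D=-1$ pointwise in $D$. Also $u_D>0$ in $D$, since $Lu_D\ge0$ at any zero.
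- Solutions of $(-\Delta_p)^su=f$ in $D$ with $f$ bounded are continuous on $\mathbb R^n$ [IMS].

## 3. Proof of Theorem A

Let $A\subset(0,\infty)$ be a bounded open set containing an interval $(0,\delta)$. Define $\Lambda(A)>0$ by
$$\log\Lambda(A)=\int_0^\infty\big(\mathbf 1_A-\mathbf 1_{(0,1)}\big)\frac{dr}r.$$
Then $\Lambda$ is monotone under inclusion, and $\Lambda((0,a))=a$. The next lemma is a relative of the complemented Brunn–Minkowski inequalities of Milman–Rotem [MR].

**Lemma 1.** *For two such sets, $\Lambda(A+B)\ge\Lambda(A)+\Lambda(B)$.*

*Proof.* Let $d\nu=dr/r$, $a=\Lambda(A)$ and $b=\Lambda(B)$. For small $\varepsilon$, the sets $A'=A\cap(\varepsilon a,\infty)$ and $B'=B\cap(\varepsilon b,\infty)$ both have $\nu$-measure $\log(1/\varepsilon)$.

Apply the Borell–Brascamp–Lieb inequality with $d=1$, $t=-1$ to the functions $\mathbf 1_{A'}/r$, $\mathbf 1_{B'}/r$ and $\mathbf 1_{(A'+B')/2}/r$. Since $\nu$ is dilation invariant, this gives $\nu(A'+B')\ge\log(1/\varepsilon)$.

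On the other hand, $A'+B'\subset(A+B)\cap(\varepsilon(a+b),\infty)$. For small $\varepsilon$ the latter set has $\nu$-measure $\log\frac{\Lambda(A+B)}{\varepsilon(a+b)}$. ∎

Let $v\ge0$ be continuous with compact support, and let $v(x)>0$. For $m>0$ put
$$A_v(x,\theta,m)=\{r>0:v(x+r\theta)>mr\}.$$
This set is bounded and open, and contains an interval $(0,\delta)$.

**Lemma 2.** *Let $h=v(x)>0$. Suppose $|v(y)-h|\le C|y-x|^\beta$ for all $y$, where $\alpha/2<\beta\le1$. Then, as $M\to\infty$,*
$$\int_{S^{n-1}}\int_0^M\alpha m^{\alpha-1}\log\frac{m\,\Lambda(A_v(x,\theta,m))}{h}\,dm\,d\mu(\theta)=L_{h/M}(v^\alpha)(x)+o(1).$$

*Proof.* Fix $\theta$, and put $g(r)=v(x+r\theta)$ and $\varepsilon=h/M$. The logarithm equals
$$\int_0^\infty\big(\mathbf 1_{\{g(r)>mr\}}-\mathbf 1_{\{h>mr\}}\big)\frac{dr}r.$$
By Fubini's theorem, the integral in $m$ is
$$\int_0^\infty\big[\min(g(r),Mr)^\alpha-\min(h,Mr)^\alpha\big]\frac{dr}{r^{1+\alpha}}.\tag{4}$$
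The interchange is justified because the difference of indicators has one sign for each $r$, and the bracket is bounded and vanishes for small $r$.

We compare the bracket with $(g^\alpha-h^\alpha)\mathbf 1_{\{r>\varepsilon\}}$. Let $\delta=C(2\varepsilon)^\beta/h$, and take $M$ so large that $\delta\le1/2$.

- If $r\le\varepsilon(1-\delta)$, then $Mr\le\min(g(r),h)$. Both expressions vanish.
- If $r\ge\varepsilon(1+\delta)$, then $h+Cr^\beta\le Mr$. Indeed this holds at the endpoint, and $(h+Cr^\beta)/r$ is decreasing. So the two expressions agree.
- The remaining interval has length $2\varepsilon\delta$, and both expressions are $O(\delta)$ on it.

Hence (4) differs from $\int_\varepsilon^\infty(g^\alpha-h^\alpha)r^{-1-\alpha}dr$ by $O(\delta^2\varepsilon^{-\alpha})=O(\varepsilon^{2\beta-\alpha})$, uniformly in $\theta$. ∎

**Proof of (1).** Choose smooth open sets $D_i\Subset\Omega_i$. Then choose a smooth open set $D$ with $\overline D_0+\overline D_1\subset D\subset\Omega_0+\Omega_1$. Put $v_i=u_{D_i}^{1/\alpha}$ and $v=u_D^{1/\alpha}$. At each point where they are positive, these functions satisfy the hypothesis of Lemma 2 with $\beta=\min(1,\alpha)$.

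Since $v>0$ on $\overline D_0+\overline D_1$, the maximum
$$\kappa=\max_{y\in\overline D_0,\ z\in\overline D_1}\frac{v_0(y)+v_1(z)}{v(y+z)}>0$$
is attained at some $(x_0,x_1)$. We claim that $\kappa\le1$. Put $w=\kappa v$, $x=x_0+x_1$, $h_i=v_i(x_i)$ and $h=w(x)=h_0+h_1$.

Suppose first that $h_0,h_1>0$. Fix $\theta$ and $m$, and write $A_i=A_{v_i}(x_i,\theta,m)$ and $A=A_w(x,\theta,m)$. If $r_i\in A_i$, then $x_i+r_i\theta\in D_i$, and so
$$w(x+(r_0+r_1)\theta)\ge v_0(x_0+r_0\theta)+v_1(x_1+r_1\theta)>m(r_0+r_1).$$
Thus $A_0+A_1\subset A$. Lemma 1 and the concavity of the logarithm give
$$\log\frac{m\Lambda(A)}h\ge\frac{h_0}h\log\frac{m\Lambda(A_0)}{h_0}+\frac{h_1}h\log\frac{m\Lambda(A_1)}{h_1}.$$
Integrate as in Lemma 2 and let $M\to\infty$. We obtain
$$-\kappa^\alpha=L(w^\alpha)(x)\ge\frac{h_0}h\,Lu_{D_0}(x_0)+\frac{h_1}h\,Lu_{D_1}(x_1)=-1.$$

If instead $h_1=0$, then $h=h_0$ and $A_0\subset A$. Lemma 2 again gives $-\kappa^\alpha\ge Lu_{D_0}(x_0)=-1$. The case $h_0=0$ is symmetric.

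So $\kappa\le1$. Since $u_D\le u_{\Omega_0+\Omega_1}$, letting $D_i$ exhaust $\Omega_i$ proves (1) for a.e. $(y,z)$. Continuity gives it for all $(y,z)$. ∎

## 4. Proof of Theorem B

In this section $\alpha=sp$, which may exceed $2$. Thus
$$p-2\le\alpha<p,\qquad q(p-1)=\alpha+\gamma.$$
Put $k(\xi)=|\xi|^{-n-\alpha}$ and
$$N_\varepsilon u(x)=\int_{|\xi|>\varepsilon}J(u(x+\xi)-u(x))\,k(\xi)\,d\xi.$$
Split $\mathcal E=\mathcal E_{<\varepsilon}+\mathcal E_{>\varepsilon}$ according to the size of $|x-y|$. For bounded $u$ and integrable $\varphi$, symmetry gives $\mathcal E_{>\varepsilon}(u,\varphi)=-\int\varphi\,N_\varepsilon u$.

We combine the Minkowski convolution with the envelope method of Alvarez–Lasry–Lions [ALL].

### 4.1 The operator on concave profiles

Let $w$ be nonnegative, concave and upper semicontinuous on a convex body $Q$. Assume it is positive in the interior and zero on $\partial Q$, and extend it by zero. Write
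$$\operatorname{hyp}w=\{(y,z):y\in Q,\ 0\le z\le w(y)\}.$$
Let $x$ be an interior point, $h=w(x)$, and $b$ a supergradient of $w$ at $x$. The *profile of $w$ at $x$* is $g(\xi)=w(x+h\xi)/h$. It satisfies
$$g(0)=1,\qquad g(\xi)\le\ell(\xi):=(1+b\cdot\xi)_+.$$
Let $F(z)=J(z^q-1)$, an increasing function on $[0,\infty)$. Scaling gives
$$N_\varepsilon(w^q)(x)=h^\gamma I_{\varepsilon/h}(g),\qquad I_\varepsilon(g):=\int_{|\xi|>\varepsilon}F(g)\,k.\tag{5}$$

For $|t|\le1/2$ we have $|F(1+t)+F(1-t)|\le C|t|^p$. Pairing $\xi$ with $-\xi$ therefore gives
$$\Big|\int_{\varepsilon'<|\xi|<\varepsilon}F(\ell)\,k\Big|\le C|b|^p\varepsilon^{p-\alpha}\qquad(\varepsilon|b|\le1/2).\tag{6}$$
If $g$ is supported in the open ball $B_R$, it follows that $I(g)=\lim_{\varepsilon\to0}I_\varepsilon(g)$ exists in $[-\infty,\infty)$, and
$$I(g)=c(b,R)-\mathcal D(g),\qquad\mathcal D(g)=\int_{B_R}\big(F(\ell)-F(g)\big)k\in[0,\infty].\tag{7}$$
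The finite constant $c(b,R)$ does not depend on $g$. Since $F(g)\le F(\ell)$, (6) also gives
$$I_\varepsilon(g)\ge I(g)-C|b|^p\varepsilon^{p-\alpha}\qquad(\varepsilon|b|\le1/2).\tag{8}$$

**Lemma 3.** *The function $t\mapsto t^{-\alpha}F'(1+t)$ is nonincreasing on $(0,\infty)$.*

*Proof.* For $z>1$ we have $F'(z)=q(p-1)z^{q-1}(z^q-1)^{p-2}$. With $y=t/(1+t)$,
$$t\frac d{dt}\log F'(1+t)=(q-1)y+(p-2)E,\qquad E=\frac{qy}{1-(1-y)^q}.$$
Note that $qy\le E\le\max(1,q)$. We check that the displayed derivative is at most $\alpha$.

- If $p\le2$, it is at most $(q-1)y+(p-2)qy=(\alpha+\gamma-1)y\le\alpha$.
- If $p>2$ and $q\ge1$, it is at most $q-1+(p-2)q=\alpha+\gamma-1\le\alpha$.
- If $p>2$ and $q<1$, it is at most $p-2\le\alpha$. ∎

**Lemma 4.** *Let $g,g_1,\dots,g_N$ be profiles with a common supergradient $b$ at $0$. Suppose $\operatorname{hyp}g\supset\sum_jc_j\operatorname{hyp}g_j$, where $c_j>0$ and $\sum c_j=1$. Then $I(g)\ge\sum_jc_jI(g_j)$.*

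*Proof.* Choose one $R$ for all the profiles. By (7) it suffices to show $\mathcal D(g)\le\sum c_j\mathcal D(g_j)$. In polar coordinates, the direction $\theta$ contributes
$$\int_0^R\int_{g(r\theta)}^{\ell(r\theta)}F'(z)\,r^{-1-\alpha}\,dz\,dr$$
to $\mathcal D(g)$. We split this integral at $z=1$.

*The part with $z<1$.* Slice horizontally. For $0<z<1$ put
$$\rho_g(z)=\max\{r\ge0:g(r\theta)\ge z\},\qquad\bar r(z)=\sup\{0\le r<R:\ell(r\theta)>z\}.$$
This part equals
$$\frac1\alpha\int_0^1F'(z)\big(\rho_g(z)^{-\alpha}-\bar r(z)^{-\alpha}\big)dz.$$
The inclusion of hypographs gives $\rho_g\ge\sum c_j\rho_{g_j}$. Since $\rho\mapsto\rho^{-\alpha}$ is convex and decreasing, this part satisfies the required inequality.

*The part with $z>1$.* It is empty unless $b\cdot\theta>0$. In that case slice along the rays $z=1+mr$, for $0<m<b\cdot\theta$. By concavity, $\{r\ge0:g(r\theta)\ge1+mr\}$ is an interval $[0,\sigma_g(m)]$. This part equals
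$$\int_0^{b\cdot\theta}\int_{\sigma_g(m)}^RF'(1+mr)\,r^{-\alpha}\,dr\,dm.$$
Again $\sigma_g\ge\sum c_j\sigma_{g_j}$. By Lemma 3, the inner integral is a convex nonincreasing function of its lower limit, with values in $[0,\infty]$. So this part also satisfies the required inequality. ∎

### 4.2 The envelopes

Choose smooth convex domains $D_i\Subset\Omega_i$. By exhaustion, it suffices to prove (3) on $D_0\times D_1$, with $u_i$ replaced by the solution on $D_i$ with right-hand side $a_i^\gamma$. We keep the name $u_i$ for this solution, which is continuous on $\mathbb R^n$. The function $u$ is unchanged. Put
$$K_i=\operatorname{conv}\{(y,z):y\in\overline D_i,\ 0\le z\le u_i(y)^{1/q}\},\qquad K=K_0+K_1.$$
Then $K_i=\operatorname{hyp}w_i$ and $K=\operatorname{hyp}w$, for concave functions $w_i$ on $\overline D_i$ and $w$ on $\overline D$, where $D=D_0+D_1$.

These functions are positive in the interiors. They vanish on the boundaries, because a convex combination or sum that involves an interior point is interior. Moreover,
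$$w(y+z)\ge u_0(y)^{1/q}+u_1(z)^{1/q}\qquad(y\in D_0,\ z\in D_1).$$
It remains to prove $w^q\le u$.

**Lemma 5.** *Let $(x_*,h)$ be an extreme point of $K_i$ with $h>0$, and let $g$ be the profile of $w_i$ at $x_*$. Then $I(g)\ge-(a_i(x_*)/h)^\gamma$.*

*Proof.* Such a point satisfies $x_*\in D_i$ and $h=w_i(x_*)=u_i(x_*)^{1/q}$.

Assume first that the point is exposed. Then there is an affine function $\tilde\ell\ge w_i$ on $\overline D_i$, with equality only at $x_*$. Put $\psi=\tilde\ell^{\,q}$ and
$$\varphi=(u_i-\psi+\delta)_+\mathbf 1_{D_i}.$$
As $\delta\downarrow0$, the supports of these nonzero functions shrink to $x_*$. In particular, $\varphi\in W_0^{s,p}(D_i)$ for small $\delta$.

Fix a small $\varepsilon$ with $B_{2\varepsilon}(x_*)\subset D_i$, and take $\delta$ so small that $\varphi$ is supported in $B_\varepsilon(x_*)$. On $D_i$, the function $\varphi$ is a nondecreasing function of $u_i-\psi$. Since $J$ is increasing,
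$$\mathcal E_{<\varepsilon}(u_i,\varphi)\ge\mathcal E_{<\varepsilon}(\psi,\varphi)\ge-C\varepsilon^{p-\alpha}\int\varphi.$$
The second inequality follows from symmetry and the rescaled estimate (6). The equation for $u_i$ now gives
$$\int a_i^\gamma\varphi\ge-C\varepsilon^{p-\alpha}\int\varphi-\int\varphi\,N_\varepsilon u_i.$$
The function $N_\varepsilon u_i$ is continuous. Dividing by $\int\varphi$ and letting $\delta\to0$, we get
$$N_\varepsilon u_i(x_*)\ge-a_i(x_*)^\gamma-C\varepsilon^{p-\alpha}.\tag{9}$$

On compact subsets of $D_i$, the function $w_i$ is bounded away from zero and its supergradients are bounded. So $C$ and the admissible range of $\varepsilon$ are locally uniform in $x_*$. By Straszewicz's theorem [Sc, §1.4], every extreme point of a convex body is a limit of exposed points. Hence (9) holds at every extreme point of positive height.

Finally, $w_i^q\ge u_i$ with equality at $x_*$, so $N_\varepsilon(w_i^q)(x_*)\ge N_\varepsilon u_i(x_*)$. Apply (5) and let $\varepsilon\to0$. ∎

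### 4.3 The convolution is a subsolution

Let $x\in D$ and $h=w(x)$. Let $g$ be the profile of $w$ at $x$, and $b$ a supergradient there.

Write $(x,h)$ as a sum of a point of $K_0$ and a point of $K_1$. Write each of these as a convex combination of extreme points. This gives
$$(x,h)=\sum_jt_j(x_j,h_j),\qquad K=\sum_jt_jK_{i(j)},$$
where $t_j>0$, each $(x_j,h_j)$ is extreme in $K_{i(j)}$, and $\sum_{i(j)=i}t_j=1$ for $i=0,1$.

The linear functional $(y,z)\mapsto z-b\cdot y$ is maximized over $K$ at $(x,h)$. Hence it is maximized over $K_{i(j)}$ at $(x_j,h_j)$. So whenever $h_j>0$, the profile $g_j$ of $w_{i(j)}$ at $x_j$ has supergradient $b$ at $0$.

Each set $K_{i(j)}-(x_j,0)$ contains the origin. We may therefore discard the indices with $h_j=0$ and obtain
$$\operatorname{hyp}g\supset\sum_{h_j>0}c_j\operatorname{hyp}g_j,\qquad c_j=\frac{t_jh_j}h,\qquad\sum_{h_j>0}c_j=1.$$
The assumptions on the sources give $\sum_jt_ja_{i(j)}(x_j)\le a(x)$. By Lemmas 4 and 5 and the concavity of $t\mapsto t^\gamma$,
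$$I(g)\ge-\sum_{h_j>0}c_j\Big(\frac{a_{i(j)}(x_j)}{h_j}\Big)^\gamma\ge-\Big(\frac{a(x)}h\Big)^\gamma.$$
Put $U=w^q$. By (5) and (8), on each compact subset of $D$ and for all small $\varepsilon$,
$$N_\varepsilon U\ge-a^\gamma-C\varepsilon^{p-\alpha}.\tag{10}$$

### 4.4 Comparison

For $\delta>0$ let $\varphi=(U-u-\delta)_+$. Since $u\ge0$, we have $\varphi=((U-\delta)_+-u)_+$. The function $(U-\delta)_+$ is Lipschitz with compact support in $D$. Hence $\varphi$ belongs to $W_0^{s,p}(\Omega)$ and has compact support in $D$.

The integral $\mathcal E(U,\varphi)$ converges absolutely, because $U$ is bounded and is Lipschitz near that support. By (10),
$$\mathcal E(U,\varphi)=-\lim_{\varepsilon\to0}\int\varphi\,N_\varepsilon U\le\int a^\gamma\varphi=\mathcal E(u,\varphi).$$
But
$$\big[J(U(x)-U(y))-J(u(x)-u(y))\big]\big(\varphi(x)-\varphi(y)\big)$$
is positive whenever $\varphi(x)\ne\varphi(y)$, and zero otherwise. So $\varphi$ is a.e. constant, and hence zero. Letting $\delta\to0$ gives $U\le u$, which proves (3). ∎

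## 5. Proof of Theorem C

On a bounded convex domain, the ground state minimizes $\int|\xi|^\alpha|\hat f|^2$ among functions of $L^2$ norm one that vanish outside the domain. It is unique up to sign, and it is positive and continuous in the domain. We use the unitary Fourier transform. Put $d=n-1$ and write the frequency variable as $(\xi,\eta)\in\mathbb R^d\times\mathbb R$.

### 5.1 Failure of log-concavity

Long jumps force polynomial tails, a familiar fact for nonlocal Schrödinger operators [CMS]. We show that log-concavity would force exponential tails. Constants below are independent of $R$.

Let $\lambda$ be the first eigenvalue of the unit ball $B\subset\mathbb R^d$. Let $\phi$ and $\lambda_R$ be the normalized ground state and first eigenvalue of $\Omega_R$. Put $\ell=R^{1/(1+\alpha)}$.

Use a product test function on $(1-\ell/R)B\times(-\ell,\ell)\subset\Omega_R$. Since $(|\xi|^2+\eta^2)^{\alpha/2}\le|\xi|^\alpha+|\eta|^\alpha$,
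$$\lambda_R\le\lambda(1-\ell/R)^{-\alpha}+C\ell^{-\alpha}\le\lambda+C\ell/R.$$
The symbol is also at least $|\xi|^\alpha$. Applying the variational principle on each slice $z=\text{const}$ gives
$$\lambda_R\ge\lambda\int(1-|z|/R)^{-\alpha}\phi^2\ge\lambda+\frac{\alpha\lambda}R\int|z|\phi^2.$$
Hence $\int|z|\phi^2\le C\ell$.

Borell's lemma [Bo1] states that a log-concave probability measure $P$ satisfies $P(|z|>t\int|z|\,dP)\le Ce^{-ct}$, with universal constants. If $\phi$ were log-concave, it would follow that
$$\int_{|z|>R/4}\phi^2\le C\exp\big(-cR^{\alpha/(1+\alpha)}\big).\tag{11}$$

Let $B'\subset\Omega_R$ be the ball of radius $1/4$ centered at $(0,R/2)$. Let $\zeta\ge0$ be a translate of a fixed nonzero smooth function, supported in $B'$. Then $(-\Delta)^{\alpha/2}\zeta\le C$ everywhere. On $\Omega_R\setminus B'$,
$$(-\Delta)^{\alpha/2}\zeta(X)=-c_{n,\alpha}\int\frac{\zeta(Y)}{|X-Y|^{n+\alpha}}\,dY\le-cR^{-n-\alpha}.$$
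Since $\int\phi\,(-\Delta)^{\alpha/2}\zeta=\lambda_R\int\phi\zeta\ge0$, we obtain
$$\int_{B'}\phi\ge cR^{-n-\alpha}\|\phi\|_1.$$
Because $\lambda_R\le C$, at least half the mass of $|\hat\phi|^2$ lies in a fixed ball. Together with $|\hat\phi|\le C\|\phi\|_1$, this gives $\|\phi\|_1\ge c$. Therefore
$$\int_{B'}\phi^2\ge cR^{-2(n+\alpha)},$$
which contradicts (11) for large $R$. ∎

### 5.2 Nonconvex superlevel sets

Now $d\ge2$. By §5.1 there is a bounded convex domain $\omega\subset\mathbb R^d$ containing $0$ whose normalized ground state $\chi$ is not log-concave. Let $\lambda$ now denote its eigenvalue. For $0<\delta\le1$ consider the convex domain
$$\Omega^\delta=\{(x,z):|z|<\delta^{-2},\ x\in(1-\delta^4z^2)\omega\}.$$
Put $f_\delta(x,t)=\delta^{-1/2}\phi_{\Omega^\delta}(x,t/\delta)$. We show that a subsequence of $f_\delta$ converges to $\chi(x)$ times a Gaussian in $t$.

Let $\tau(t)=1-\delta^2t^2$. Among normalized functions vanishing outside $\{|t|<1/\delta,\ x\in\tau(t)\omega\}$, the function $f_\delta$ minimizes $X_\delta+Y_\delta$, where
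$$X_\delta(f)=\delta^{-2}\Big(\int|\xi|^\alpha|\hat f|^2-\lambda\Big),\qquad Y_\delta(f)=\int y_\delta|\hat f|^2,$$
$$y_\delta=\delta^{-2}\big((|\xi|^2+\delta^2\eta^2)^{\alpha/2}-|\xi|^\alpha\big).$$
By concavity, $y_\delta$ increases to $y_0=\frac\alpha2|\xi|^{\alpha-2}\eta^2$ as $\delta\downarrow0$. Slicing as in §5.1 gives
$$X_\delta(f)\ge\alpha\lambda\int t^2f^2.\tag{12}$$

*Upper bound.* On $\mathbb R^d$ write $\|v\|_*^2=\frac\alpha2\int|\xi|^{\alpha-2}|\hat v|^2$. Then $\|\chi\|_*<\infty$, since $\hat\chi$ is bounded and $d+\alpha>2$. Also $\|\operatorname{div}(x\chi)\|_*<\infty$, since $x\chi\in H^{\alpha/2}$.

Let $\chi_\tau(x)=\tau^{-d/2}\chi(x/\tau)$. At $\tau=1$ we have $\partial_\tau\chi_\tau=\frac d2\chi-\operatorname{div}(x\chi)$. By scaling, $\|\partial_\tau\chi_\tau\|_*$ is bounded for $\tau$ near $1$.

Take $g\in C_c^\infty(\mathbb R)$ with $\|g\|_2=1$, and test with $f=\chi_{\tau(t)}(x)g(t)$. Then $X_\delta(f)\to\alpha\lambda\int t^2g^2$. Since $\tau'=O(\delta^2)$ on the support of $g$,
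$$Y_\delta(f)\le\int\|\partial_tf\|_*^2\,dt\longrightarrow\|\chi\|_*^2\int g'^2.$$
Consequently
$$\limsup_{\delta\to0}\,(X_\delta+Y_\delta)(f_\delta)\le\inf_{\|g\|_2=1}H(g),\qquad H(g):=\|\chi\|_*^2\int g'^2+\alpha\lambda\int t^2g^2.\tag{13}$$

*The limit.* By (13) and $y_\delta\ge y_1$, the functions $f_\delta$ are bounded in $H^{\alpha/2}(\mathbb R^n)$ as $\delta\to0$. They vanish outside $\omega\times\mathbb R$, and (12) bounds $\int t^2f_\delta^2$. So a subsequence converges in $L^2$ and a.e. to some $f\ge0$ with $\|f\|_2=1$. We may assume that the Fourier transforms also converge a.e.

Since $X_\delta(f_\delta)$ is bounded, Fatou's lemma gives $\int|\xi|^\alpha|\hat f|^2\le\lambda$. Hence a.e. slice of $f$ is a multiple of $\chi$, that is, $f=\chi(x)g(t)$. Fatou's lemma, (12) and (13) show that $g$ minimizes the harmonic oscillator energy $H$. Thus
$$f(x,t)=c\,\chi(x)e^{-\kappa t^2}\qquad\text{for some }c,\kappa>0.$$

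*Conclusion.* Suppose that every $f_\delta$ has convex superlevel sets. Then $f(\frac{P+Q}2)\ge\min(f(P),f(Q))$ for a.e. pair $P,Q\in\omega\times\mathbb R$. By continuity this holds for all pairs.

Given $x_0,x_1\in\omega$, apply it to the points $(x_i,t_i)$ with $t_i=S+\log\chi(x_i)/(2\kappa S)$, and let $S\to\infty$. At both points, $\log(f/c)=-\kappa S^2+o(1)$. At their midpoint,
$$\log(f/c)=-\kappa S^2+\log\chi\Big(\frac{x_0+x_1}2\Big)-\frac{\log\chi(x_0)+\log\chi(x_1)}2+o(1).$$
So $\log\chi$ is midpoint concave and, being continuous, concave. This contradicts the choice of $\omega$. ∎

## 6. Questions left open

This paper does not decide Theorem B for $p(1-s)>2$, the convexity of superlevel sets of fractional ground states in the plane, or the Brunn–Minkowski inequality for the first fractional eigenvalue.
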